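# Entropy is smooth exactly on strongly positively recurrent manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schapira and Tapie proved that the entropy of a strongly positively recurrent (SPR) negatively curved manifold is $C^1$ along uniformly $C^1$ perturbations of the metric. We prove that it is $C^k$ along uniformly $C^k$ perturbations for every $k\in\{2,3,\dots,\infty,\omega\}$, with no loss of derivatives, and we compute its second derivative. Conversely, if the manifold is not SPR, the entropy has a corner along some uniformly smooth conformal perturbation. We also prove that the critical exponent of any SPR Kleinian group is real analytic under quasiconformal deformation. The main tool is a transfer operator with a spectral gap, built on the fundamental group without a Markov coding.

## 1. Introduction

Let $M=X/\Gamma$ be a manifold with universal cover $X$, carrying a complete metric $g$ of pinched negative curvature. Assume that $\Gamma$ is nonelementary and fix $o\in X$. For $E\subset\Gamma$ put
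$$\delta(E)=\limsup_{T\to\infty}\frac1T\log\#\{\gamma\in E: d(o,\gamma o)\le T\}.$$
The *entropy* is $h(g)=\delta(\Gamma)$. By Otal and Peigné [OP], it equals the topological entropy of the geodesic flow when the derivatives of the curvature are bounded. Our proofs do not use this identification.

For a nonempty compact set $K\subset X$, let $\Gamma_K$ be the set of $\gamma$ for which there are $x,y\in K$ with
$$[x,\gamma y]\cap\Gamma K\subset K\cup\gamma K .$$
The metric, or the action, is *SPR* if $\delta(\Gamma_K)<\delta(\Gamma)$ for some $K$. In [ST], $K$ ranges over "nice preimages" of compact subsets of $M$. All proofs below work with either convention.

### Known results

On closed manifolds, Katok, Knieper, Pollicott and Weiss [KKPW] proved that entropy is smooth along smooth families and analytic along analytic families. Katok, Knieper and Weiss [KKW] computed its first derivative. Contreras [Co] proved that it is $C^r$ for $C^r$ perturbations of hyperbolic flows, which for geodesic flows means $C^{r+1}$ metrics.

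When the nonwandering set is not compact, the best general result I know is that of Schapira and Tapie [ST]: *on an SPR manifold, entropy is $C^1$ along uniformly $C^1$ families*. They guessed that phase transitions can occur when the manifold is not SPR. Later work on strong positive recurrence [Ve, GST, CTW] concerns pressure at infinity and equilibrium states. The recent regularity theorem of Reyes and Wang for relatively Anosov groups [RW] is also a $C^1$ result.

In the noncompact case, I know higher regularity only for special deformations, such as those of Kleinian groups with a Markov coding. Analyticity of the Hausdorff dimension of the limit set is due to Ruelle [Ru1] and Anderson–Rocha [AR] for convex cocompact groups. It was extended to cusped quasi-Fuchsian groups in [HZ, BCK], and [HZ] also gives an infinitely generated example. Huo and Shao [HS] treat geometrically finite groups that have an even-cornered fundamental polyhedron. Analyticity fails for some infinitely generated groups [AZ, HZ].

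### New results

Consider a collection of maps between finite-dimensional normed spaces, all defined on balls of one fixed radius about the origin. We call the collection *$C^k$-uniform* in the following cases.

* For $k<\infty$: the derivatives of order at most $k$ have a common bound and a common modulus of continuity.
* For $k=\infty$: this holds for every finite order.
* For $k=\omega$: the maps extend holomorphically, with a common bound, to complex balls of one fixed radius.

**Definition.** Let $g_\lambda$, for $\lambda$ near $0\in\mathbb R^m$, be complete metrics on $M$ whose sectional curvatures have a common negative upper bound. The family is *uniformly $C^k$* if every $x\in X$ is the centre of a chart $\phi_x$ such that the matrices $G_x(\lambda,u)$ of $\phi_x^*g_\lambda$, together with their inverses, form a $C^k$-uniform collection.

The charts are on $X$, so cusps are allowed. Every $C^k$ family of negatively curved metrics on a closed manifold qualifies.

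For noncompact examples, let $g_0$ be smooth, with its curvature tensor and the first $k-1$ covariant derivatives of that tensor bounded. For $k=2$ this is the standing assumption of [ST]. Harmonic charts give uniform $C^{k,\alpha}$ bounds on $g_0$ [HH]. Hence every $C^k$ perturbation supported in a fixed compact set is uniformly $C^k$. So is every perturbation with $\partial_\lambda^i\nabla^jg_\lambda$ bounded for $i+j\le k+1$.

**Theorem A.** *Let $k\in\{2,3,\dots,\infty,\omega\}$, and let $(g_\lambda)$ be a uniformly $C^k$ family with $g_0$ SPR. Then $\lambda\mapsto h(g_\lambda)$ is $C^k$ near $0$.*

*Suppose also that $m=1$ and $k\ge3$. Put $\ell_\lambda(\gamma)=d_{g_\lambda}(o,\gamma o)$ and $h=h(g_0)$, and let dots denote derivatives at $\lambda=0$. Then*
$$\dot h=-h\langle\dot\ell\rangle,\qquad 
\ddot h=\big\langle(\dot h\,\ell_0+h\dot\ell)^2\big\rangle-h\langle\ddot\ell\rangle+\frac{2\dot h^2}{h},\tag{1}$$
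*where each bracket is a limit, which exists:*
$$\langle u\rangle=\lim_{s\downarrow h}\frac{\sum_\gamma u(\gamma)e^{-s\ell_0(\gamma)}}{\sum_\gamma \ell_0(\gamma)e^{-s\ell_0(\gamma)}}.$$

The regularity is optimal, since $h(c(\lambda)^2g_0)=h(g_0)/c(\lambda)$. For finite $k$, Theorem A needs one derivative fewer than the results quoted above, even on closed manifolds. The SPR hypothesis is also optimal.

**Theorem B.** *Let $2\le k\le\infty$, and suppose that the constant family $g_0$ is uniformly $C^k$. If $g_0$ is not SPR, there is $f:M\to[-1,1]$ such that, for $t$ near $0$, the family $g_t=e^{2tf}g_0$ is uniformly $C^k$ and*
$$h(g_t)=e^{|t|}h(g_0).$$

For such $g_0$ the following are therefore equivalent, which confirms the guess of [ST]:

1. $g_0$ is SPR.
2. Entropy is differentiable at $g_0$ along every uniformly $C^k$ family.
3. Entropy is $C^k$ near $g_0$ along every uniformly $C^k$ family.

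**Theorem C.** *Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be a nonelementary SPR Kleinian group. Let $(f_z)$ be a holomorphic motion of the Riemann sphere over a polydisc, with $f_0=\mathrm{id}$, such that each $\Gamma_z=f_z\Gamma f_z^{-1}$ consists of Möbius maps. Then the critical exponent of $\Gamma_z$ is real analytic near $z=0$.*

The critical exponent is the Hausdorff dimension of the conical limit set [BJ]. Geometrically finite hyperbolic manifolds are SPR [ST, §7.3], and torsion can be removed by passing to a subgroup of finite index. So the dimension of the limit set is analytic on the quasiconformal deformation space of *every* nonelementary geometrically finite Kleinian group. Theorem C also covers infinitely generated SPR groups.

**Method and credits.** We cut a geodesic from $o$ to $\gamma o$ at a randomly chosen nearby orbit point, with probabilities that are Lipschitz in $\gamma$. This gives an exact renewal formula for Poincaré series. The model is the spectral gap for SPR Markov shifts of Cyr and Sarig [CS]. Transfer operators made from weighted contractions go back to Ruelle [Ru2]. Lemma 2.2 is a standard extension lemma (compare [Ya]). The recovery of the last derivative in §3 is in the spirit of [Co].

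Throughout, $C$ denotes a constant that may change from line to line. The comparison theorems and variation formulas we use hold for $C^2$ metrics.

## 2. The critical exponent is analytic in the length function

In this section $X$ is any proper CAT($-1$) space. The group $\Gamma$ is a nonelementary discrete SPR group of isometries with $\delta=\delta(\Gamma)<\infty$.

Write $|\gamma|=\ell_0(\gamma)=d(o,\gamma o)$ and $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$. In distances and Gromov products we identify $\gamma$ with $\gamma o$, and we omit the base point when it is $o$.

CAT($-1$) spaces are strongly hyperbolic [NS]:
$$e^{-(x|z)_w}\le e^{-(x|y)_w}+e^{-(y|z)_w}.$$
Since $(x|y)_w\le d(w,x)$, it follows that
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-1,\qquad |(x|y)_w-(x|z)_w|\le e^{d(w,x)-(y|z)_w}.\tag{2}$$
We also use the identities
$$|a\eta|=|a|+|\eta|-2(a^{-1}|\eta),\qquad (a\eta|a\eta')=(\eta|\eta')+|a|-(a^{-1}|\eta)-(a^{-1}|\eta').\tag{3}$$

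Setting $\rho(\gamma,\eta)=e^{-(\gamma|\eta)}$ for $\gamma\ne\eta$ defines a metric on $\Gamma$. By (2) and (3), the maps $\eta\mapsto(a|\eta)$ and $\eta\mapsto a\eta$ are $e^{|a|}$-Lipschitz.

The metric $\rho$ is totally bounded. Indeed, cover the sphere of radius $t$ about $o$ by finitely many sets of diameter at most $1$. If $[o,\gamma o]$ and $[o,\eta o]$ meet the same set, then $(\gamma|\eta)\ge t-1$. Only finitely many $\gamma$ have $|\gamma|<t$.

Let $C^\alpha$ be the Banach algebra of complex $\alpha$-Hölder functions on $(\Gamma,\rho)$, with norm $\|f\|_\alpha=\|f\|_\infty+|f|_\alpha$. Its unit ball is compact for $\|\cdot\|_\infty$.

For $\psi:\Gamma\to\mathbb C$ put $\psi_a(\eta)=\psi(a\eta)-\psi(\eta)$. Given $0<\alpha<\varepsilon<1$, let $\mathcal H$ be the Banach space of functions with $\psi(\mathrm{id})=0$ and
$$\|\psi\|=\sup_{a\in\Gamma}\max\Big\{\frac{\|\psi_a\|_\infty}{1+|a|},\ e^{-\varepsilon|a|}|\psi_a|_\alpha\Big\}<\infty .$$
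Let $\mathcal H_{\mathbb R}$ be its real part. The function $(\ell_0)_a$ is bounded by $|a|$ and is $2e^{|a|}$-Lipschitz, so $\ell_0\in\mathcal H_{\mathbb R}$. For $\ell$ near $\ell_0$ in $\mathcal H_{\mathbb R}$, let $\Delta(\ell)$ be the abscissa of convergence of $\sum_\gamma e^{-s\ell(\gamma)}$.

Fix $K$ with $\delta(\Gamma_K)<\delta$, and fix $\varepsilon\in(0,1)$ with $4\varepsilon<\delta-\delta(\Gamma_K)$.

**Theorem 2.1.** *For every $\alpha\in(0,\varepsilon)$, the function $\Delta$ is real analytic near $\ell_0$ in $\mathcal H_{\mathbb R}$.*

### 2.1. A partition of unity

**Lemma 2.2.** *There are a finite set $F\subset\Gamma$ and $R_0>0$ such that, for all $\gamma,\eta\in\Gamma$, some $u\in F$ satisfies*
$$((\gamma u)^{-1}|\eta)\le R_0,\qquad (\gamma|\gamma u\eta)\ge|\gamma|-R_0 .$$

*Proof.* Take high powers $u_1,u_2,u_3$ of three loxodromic elements with disjoint pairs of fixed points. For some $D$ we then have $(u_i|u_j)\le D$ and $(u_i^{-1}|u_j^{-1})\le D$ for $i\neq j$, and $|u_i|>2D+3$.

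By (2), at most one index has $(\gamma^{-1}|u_i)>D+1$, and at most one has $(u_i^{-1}|\eta)>D+1$. Let $u$ be a remaining element. Then $(u|u\eta)=|u|-(u^{-1}|\eta)>D+2$, so (2) gives $(\gamma^{-1}|u\eta)\le D+2$. Hence
$$|\gamma u\eta|\ge|\gamma|+|u|+|\eta|-2(2D+3).$$
Both claims follow with $R_0=2D+3$. ∎

Choose $r_0$ with $K\subset B(o,r_0)$. Put $R=\max(R_0,2r_0+1)$ and $T=2R+3$. Let $\zeta:\mathbb R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $(-\infty,R]$ and to $0$ on $[R+1,\infty)$. For $a\neq\mathrm{id}$ define
$$\chi_a(\gamma)=\begin{cases}\zeta\big((o|\gamma)_a\big)&\text{if }|a|\ge T,\\ \mathbf 1_{\{a\}}(\gamma)&\text{if }|a|<T.\end{cases}$$
Note that $(o|\gamma)_a=|a|-(a|\gamma)$ and $(o|a\eta)_a=(a^{-1}|\eta)$. Also $\rho(a,\gamma)\ge e^{-|a|}$ for $\gamma\ne a$. So in both cases $\chi_a$ is $e^{|a|}$-Lipschitz, with $\chi_a(a)=1$ and $\chi_a(\mathrm{id})=0$.

Enumerate $\Gamma\setminus\{\mathrm{id}\}$ as $a_1,a_2,\dots$ by nondecreasing length, and set
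$$q_{a_i}=\max_{j\le i}\chi_{a_j}-\max_{j<i}\chi_{a_j},$$
an empty maximum being $0$. Then $0\le q_a\le\chi_a$, the function $q_a$ is $2e^{|a|}$-Lipschitz, and $\sum_aq_a=1$ on $\Gamma\setminus\{\mathrm{id}\}$. Let $\mathcal A=\{a:q_a\not\equiv0\}$.

**Lemma 2.3.** *Fix $x\in K$.*

(a) *For any $T_1$, the set of $a$ such that $[x,ax]$ meets $\Gamma K$ only within $T_1$ of its endpoints has exponent at most $\delta(\Gamma_K)$.*

(b) *$\delta(\mathcal A)\le\delta(\Gamma_K)$.*

*Proof.* (a) Discard the finitely many $a$ with $d(x,ax)\le2T_1$. The midpoint of $[x,ax]$ then lies outside the closed set $\Gamma K$. On each side of the midpoint take the nearest point of $[x,ax]\cap\Gamma K$, and say these points lie in $uK$ and $avK$. Then $|u|,|v|\le T_1+2r_0$ and $u^{-1}av\in\Gamma_K$. So the set is covered by finitely many two-sided translates of $\Gamma_K$.

(b) Let $|a|\ge T$ and $q_a(\gamma)>0$, so that $(o|\gamma)_a<R+1$. We check the condition in (a) with $T_1=T+2r_0$.

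Suppose that a point of $[x,ax]\cap bK$ is farther than $T_1$ from both endpoints. Then $|b|>T$ and $d(a,b)>T$. By convexity, $bo$ is within $2r_0$ of $[o,ao]$, so $(o|a)_b\le R-1$. Consequently $|b|<|a|$ and
$$(o|b)_a=d(a,b)-(o|a)_b>R+4 .$$
Inequality (2) based at $a$ now gives $(b|\gamma)_a<R+2$. Thus $(a|\gamma)_b=d(a,b)-(b|\gamma)_a>R+1$, and (2) based at $b$ gives $(o|\gamma)_b\le R$.

So $\chi_b(\gamma)=1$, and $b$ precedes $a$ in the enumeration. This forces $q_a(\gamma)=0$, a contradiction. ∎

To obtain irreducibility, we give every possible cut a small positive probability. Let $c_a=c\,e^{-|a|^2}$, with $c>0$ so small that $\sum c_ae^{|a|}\le1$. Define
$$p_a=c_a\chi_a+\Big(1-\sum_bc_b\chi_b\Big)q_a,\qquad w_a(\eta)=p_a(a\eta).$$
Then $\sum_ap_a=1$ on $\Gamma\setminus\{\mathrm{id}\}$, and $p_a$ vanishes wherever $\chi_a$ does. Put $\bar c_a=1$ for $a\in\mathcal A$ and $\bar c_a=c_a$ otherwise. The bounds above and Lemma 2.3 give
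$$0\le w_a\le\bar c_a,\qquad \operatorname{Lip}(w_a)\le4\bar c_ae^{2|a|},\qquad\sum_a\bar c_ae^{-(\delta-4\varepsilon)|a|}<\infty.\tag{4}$$

If $|a|<T$, then $w_a$ is supported on $\{\mathrm{id}\}$. Together with (3), this shows that for all $\eta,\eta'$ in $\{w_a>0\}$:

* **(S1)** $(a^{-1}|\eta)\le R+1$;
* **(S2)** $a\eta\ne\mathrm{id}$, and either $\eta=\mathrm{id}$ or $|a\eta|\ge|\eta|+1$;
* **(S3)** $\rho(a\eta,a\eta')\le e^{-1}\rho(\eta,\eta')$.

### 2.2. The transfer operator

Define
$$\mathcal L_\psi f(\eta)=\sum_{a\ne\mathrm{id}}w_a(\eta)\,e^{-\psi_a(\eta)}f(a\eta).$$

Consider the Markov chain that moves from $\gamma\neq\mathrm{id}$ to $a^{-1}\gamma$ with probability $p_a(\gamma)$, and stops at $\mathrm{id}$. Let $\pi_n(\gamma)$ be the probability that, started at $\gamma$, it stops after exactly $n$ steps. By (S2), $\pi_n(\gamma)=0$ for $n>|\gamma|+1$, and $\sum_n\pi_n(\gamma)=1$. The exponents telescope along each path, so for real $\psi$,
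$$\mathcal L_\psi^n1(\mathrm{id})=\sum_\gamma\pi_n(\gamma)e^{-\psi(\gamma)},\qquad \sum_{n\ge0}\mathcal L^n_\psi1(\mathrm{id})=\sum_\gamma e^{-\psi(\gamma)}.\tag{5}$$

We use the following elementary estimate. If $W,f\in C^\alpha$ and $\sigma:\Gamma\to\Gamma$ is $t$-Lipschitz on $\{W\ne0\}$, then
$$|W(\eta)f(\sigma\eta)-W(\eta')f(\sigma\eta')|\le\big(|W|_\alpha\|f\|_\infty+t^\alpha|W(\eta)|\,|f|_\alpha\big)\rho(\eta,\eta')^\alpha.\tag{6}$$
If $W(\eta)$ or $W(\eta')$ vanishes, the first term alone suffices.

Put $\psi^0=\delta\ell_0$.

**Lemma 2.4.** *The map $\psi\mapsto\mathcal L_\psi$ is holomorphic from $\{\|\psi-\psi^0\|<\varepsilon\}$ to the bounded operators on $C^\alpha$.*

*Proof.* Write $\psi=\psi^0+\varphi$. By (3) and (S1),
$$w_ae^{-\psi_a}=e^{-\delta|a|}\cdot w_ae^{2\delta\min\{(a^{-1}|\cdot),\,R+1\}}\cdot e^{-\varphi_a}.$$
The middle factor is bounded by $C\bar c_a$ and is $C\bar c_ae^{2|a|}$-Lipschitz. Its $C^\alpha$ norm is therefore at most $C\bar c_ae^{2\alpha|a|}$. The last factor has norm at most $e^{\|\varphi_a\|_\infty}(1+|\varphi_a|_\alpha)\le Ce^{2\varepsilon|a|}$.

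By (6) and (S3), the $a$-th term of $\mathcal L_\psi$ has operator norm at most $C\bar c_ae^{-(\delta-4\varepsilon)|a|}$. Each term is holomorphic, because $\varphi\mapsto\varphi_a$ is a bounded linear map into the Banach algebra $C^\alpha$. By (4), the series converges uniformly. ∎

**Lemma 2.5.** *The operator $\mathcal L=\mathcal L_{\psi^0}$ has an algebraically simple eigenvalue $\mu>0$, with an eigenfunction $v$ such that $\inf v>0$. The rest of its spectrum lies in a disc of radius smaller than $\mu$.*

*Proof.* Let $\mu=\lim\|\mathcal L^n1\|_\infty^{1/n}$, the spectral radius for the sup norm. Say that $f$ is *null* if $f(\gamma)\to0$ as $|\gamma|\to\infty$. We first prove two properties.

**(P)** *If $0\le f\in C^\alpha$ is not null, then $\inf\mathcal Lf>0$.*

For some $t>0$ there are arbitrarily long $\gamma$ with $f(\gamma)\ge2t$. Fix one so long that $|f|_\alpha e^{\alpha(R_0-|\gamma|)}\le t$ and $|\gamma u|\ge T$ for all $u\in F$. Given $\eta$, Lemma 2.2 provides $a\in\gamma F$ with $\chi_a(a\eta)=1$ and $f(a\eta)\ge t$. Hence $\mathcal Lf(\eta)\ge t\min_{a\in\gamma F}c_ae^{-\delta|a|}$. This proves (P). Taking $f=1$ shows that $\mu>0$.

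**(N)** *If $f\in C^\alpha$ is null, then $\mu^{-n}\|\mathcal L^nf\|_\infty\to0$.*

Letting $|\eta|\to\infty$ in Lemma 2.2 gives $|f(\gamma)|\le|f|_\alpha e^{\alpha(R_0-|\gamma|)}$. By (S2), $\mathcal L^nf$ only involves values $f(\gamma)$ with $|\gamma|\ge n-1$. So $\|\mathcal L^nf\|_\infty\le Ce^{-\alpha n}\|\mathcal L^n1\|_\infty$, which proves (N).

*Quasi-compactness.* The function $\mathcal L^nf$ is a sum of terms $W\cdot f\circ\sigma$, where $W\ge0$ and $\sigma$ is $e^{-n}$-Lipschitz on $\{W>0\}$. The weights sum to $\mathcal L^n1$, and their $C^\alpha$ norms sum to at most $C^n$. By (6),
$$\|\mathcal L^nf\|_\alpha\le e^{-\alpha n}\|\mathcal L^n1\|_\infty\|f\|_\alpha+C^n\|f\|_\infty .$$
Hennion's theorem [He] states that inequalities $\|\mathcal L^nf\|\le r_n\|f\|+R_n\|f\|'$, with the unit ball of $\|\cdot\|$ precompact for the weaker norm $\|\cdot\|'$, bound the essential spectral radius by $\liminf r_n^{1/n}$.

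So the spectrum in $\{|z|>e^{-\alpha}\mu\}$ consists of isolated eigenvalues of finite multiplicity. All eigenvalues have modulus at most $\mu$, while the spectral radius on $C^\alpha$ is at least $\mu$. Hence some eigenfunction $f$ has an eigenvalue of modulus $\mu$.

*A positive eigenfunction.* We have $\mathcal L^n|f|\ge\mu^n|f|$, so $(t-\mathcal L)^{-1}|f|\ge|f|/(t-\mu)$ for $t>\mu$. The left side therefore has a pole at $\mu$. Its leading Laurent coefficient $v$ is nonzero and nonnegative, and satisfies $\mathcal Lv=\mu v$. By (N), $v$ is not null. By (P), $\inf v>0$.

*The peripheral spectrum.* Put $Pf=\mathcal L(vf)/(\mu v)$. This operator is positive and fixes $1$. It does not increase the sup norm, so it has no Jordan block on the unit circle.

Suppose $Pf=zf$ with $|z|=1$ and $f\neq0$. Put $u_n=\operatorname{Re}(z^nf)=P^nu_0$. The numbers $\sup u_n$ are nonincreasing, and a subsequence of $(u_n)$ tends uniformly to $u_0$. So they all equal one number $S$. Then $\inf P(S-u_0)=0$, and (P) shows that $S-u_0$ is null.

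The same argument applies to $\operatorname{Im}f$, so $f-c'$ is null for some constant $c'$. By (N), $z^nf-c'=P^n(f-c')\to0$. Hence $z=1$ and $f$ is constant. ∎

*Proof of Theorem 2.1.* An isolated simple eigenvalue and its spectral projection depend holomorphically on the operator, and the spectral gap persists [Ka]. So there are holomorphic functions $\mu(\psi)$ and $H_1(\psi)$ near $\psi^0$, with $\mu(\psi^0)=\mu$, and a number $\mu'<\mu$, such that
$$\mathcal L_\psi^n1(\mathrm{id})=H_1(\psi)\mu(\psi)^n+O(\mu'^n)$$
uniformly in $\psi$. Since $1\ge v/\sup v$, we have $H_1(\psi^0)>0$. For real $\psi$, the eigenvalue $\mu(\psi)$ is real and positive.

By (5), for real $\psi$ near $\psi^0$, the series $\sum e^{-\psi(\gamma)}$ converges if and only if $\mu(\psi)<1$. Taking $\psi=s\ell_0$ with $s$ on either side of $\delta$ gives $\mu=1$. When the series converges, we get
$$\sum_\gamma e^{-\psi(\gamma)}=\frac{H(\psi)}{1-\mu(\psi)},\qquad H\text{ holomorphic near }\psi^0,\quad H(\psi^0)>0.\tag{7}$$

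Since $\pi_n(\gamma)>0$ forces $|\gamma|\ge n-1$, formula (5) gives $\mu(\psi^0+t\ell_0)\le e^{-t}$ for small $t>0$. Thus
$$D\mu(\psi^0)\ell_0\le-1.\tag{8}$$
By the analytic implicit function theorem, the equation $\mu(s\ell)=1$ has a unique solution $s(\ell)$ near $\delta$, and this solution is analytic in $\ell$. By (8) and the convergence criterion, $s(\ell)=\Delta(\ell)$. ∎

## 3. Families of length functions

Keep the setting of §2. Let $k\ge2$ be finite or equal to $\omega$, and let $U=(-r,r)^m$.

For $j=0,1,2$, define norms $\|\cdot\|_{(j)}$ on functions of $\lambda\in U$. If $k$ is finite, take the Hölder norm of $C^{k-j/3}(U)$. If $k=\omega$, take the sup norm of the holomorphic extension to the polydisc of radius $r/2^j$. There is $\theta_0\in(0,1)$ such that
$$\|f\|_{(j+1)}\le C\,\big(\sup_U|f|\big)^\theta\,\|f\|_{(j)}^{1-\theta}\qquad(j=0,1,\ \ 0\le\theta\le\theta_0).\tag{9}$$
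For finite $k$ this is the usual interpolation inequality for Hölder norms. For $k=\omega$ it is the two-constants theorem, applied in one variable at a time.

**Proposition 3.1.** *Let $\ell_\lambda:\Gamma\to\mathbb R$, for $\lambda\in U$, satisfy $\ell_\lambda(\mathrm{id})=0$ and $\ell_0=|\cdot|$. Put $b_{a,\eta}(\lambda)=\ell_\lambda(a\eta)-\ell_\lambda(\eta)$. Assume that, for some $C,\kappa>0$ and all $a,\eta,\eta'$:*

* **(H1)** $\sup_U|b_{a,\eta}-b_{a,\eta'}|\le Ce^{C|a|}\rho(\eta,\eta')^\kappa$;
* **(H2)** $\|b_{a,\eta}\|_{(1)}\le C(1+|a|)$;
* **(H3)** *if $k$ is finite, the functions $\lambda\mapsto\ell_\lambda(\gamma)/(1+|\gamma|)$ are $C^k$-uniform.*

*Then, for small $\alpha$, the map $\lambda\mapsto\ell_\lambda\in\mathcal H_{\mathbb R}$ is $C^{k-1}$ near $0$ (analytic if $k=\omega$). Moreover $\lambda\mapsto\Delta(\ell_\lambda)$ is $C^k$ near $0$.*

*Proof.* Apply (9) with $j=1$ and $\theta=\alpha/\kappa$. For small $\alpha$,
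$$\|b_{a,\eta}-b_{a,\eta'}\|_{(2)}\le C(1+|a|)e^{C\theta|a|}\rho(\eta,\eta')^\alpha\le C'e^{\varepsilon|a|}\rho(\eta,\eta')^\alpha .$$
The norm of $\mathcal H$ is a supremum of absolute values of linear functionals. By this estimate and (H2), these functionals, evaluated on $\ell_\lambda$, have uniformly bounded $\|\cdot\|_{(2)}$ norm.

If $k=\omega$, Cauchy's estimates show that the Taylor series of $\ell_\lambda$ converges in $\mathcal H$ near $0$, and Theorem 2.1 finishes the proof. If $k$ is finite, the uniform $C^{k-1,1/3}$ bound and Taylor's formula show that $\lambda\mapsto\ell_\lambda\in\mathcal H$ is $C^{k-1}$. It remains to gain one derivative.

Put $\|\psi\|_w=\sup_\gamma|\psi(\gamma)|/(1+|\gamma|)$, so that $\|\psi\|_w\le\|\psi\|$. Let $\mathcal W$ be the closure of $\mathcal H_{\mathbb R}$ among the functions of finite $\|\cdot\|_w$ norm. By (H3), the map $\lambda\mapsto\ell_\lambda\in\mathcal W$ is $C^k$.

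If $\|\ell-\ell_0\|_w\le\frac12$, then $1+|\gamma|\le2\ell(\gamma)+2$ and $\Delta(\ell)\le2\delta$. For two such functions with $\|\ell-\ell'\|_w=t$, we get $\ell'\le(1+2t)\ell+2t$, and so $\Delta(\ell)\le(1+2t)\Delta(\ell')$. Therefore
$$|\Delta(\ell)-\Delta(\ell')|\le4\delta\|\ell-\ell'\|_w .$$
It follows that $\Lambda_\lambda=D\Delta(\ell_\lambda)$ extends to $\mathcal W$ with norm at most $4\delta$. By density, $\Lambda_\lambda\varphi$ is jointly continuous in $\lambda$ and $\varphi\in\mathcal W$.

Let $\nu$ be a multi-index of order $k-1$, and put $\varphi_\lambda=\partial^\nu\ell_\lambda$. By the chain rule, $\partial^\nu[\Delta(\ell_\lambda)]$ equals $\Lambda_\lambda\varphi_\lambda$ plus terms involving only derivatives of $\ell_\lambda$ of order at most $k-2$. Those terms are $C^1$.

The map $\varphi_\lambda$ is continuous into $\mathcal H$ and $C^1$ into $\mathcal W$. From
$$\Lambda_{\lambda'}\varphi_{\lambda'}-\Lambda_\lambda\varphi_\lambda=(\Lambda_{\lambda'}-\Lambda_\lambda)\varphi_{\lambda'}+\Lambda_\lambda(\varphi_{\lambda'}-\varphi_\lambda)$$
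we see that $\Lambda_\lambda\varphi_\lambda$ has partial derivatives $D^2\Delta(\ell_\lambda)[\partial_i\ell_\lambda,\varphi_\lambda]+\Lambda_\lambda\partial_i\varphi_\lambda$. These are continuous. ∎

## 4. Distances in a uniformly $C^k$ family

Let $(g_\lambda)$ be uniformly $C^k$, rescaled so that all curvatures are at most $-1$. Write $d_\lambda$ for the distance on $X$. We use the conventions $\infty-1=\infty$ and $\omega-1=\omega$.

After shrinking the common radius, uniform collections are stable under composition and under solving differential equations with uniform coefficients. We also use the implicit function theorem in the following form:

> If the maps $\Phi(\lambda,u)$ are $C^j$-uniform with $j\ge1$, $\Phi(0,0)=0$ and $\|\partial_u\Phi(0,0)^{-1}\|\le C$, then the implicit functions $u(\lambda)$ are $C^j$-uniform.

Indeed, $u\mapsto u-\partial_u\Phi(0,0)^{-1}\Phi(\lambda,u)$ is a contraction on a ball of uniform radius (a complex ball if $j=\omega$), and $Du=-(\partial_u\Phi)^{-1}\partial_\lambda\Phi$. The constants do not depend on the dimension. For $j\le\infty$, the radius depends only on the $C^1$ data.

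**Lemma 4.1.** *The functions $E_x(\lambda,u,u')=d_\lambda(\phi_x(u),\phi_x(u'))^2$ are $C^k$-uniform. So are the transition maps $\phi_x^{-1}\circ\phi_{x'}$, for $d_0(x,x')$ below a fixed small constant.*

*Proof.* The Christoffel symbols are $C^{k-1}$-uniform. Solve the geodesic equation and apply the implicit function theorem to the initial velocity. This shows that the geodesic $c:[0,1]\to\mathbb R^{\dim M}$ from $u$ to $u'$, and its velocity, are $C^{k-1}$-uniform in $(\lambda,u,u')$. This geodesic is minimizing in $X$. The first variation formulas
$$\partial_uE_x=-2G_x(c'(0),\cdot),\qquad\partial_{u'}E_x=2G_x(c'(1),\cdot),\qquad\partial_\lambda E_x=\int_0^1\partial_\lambda G_x(c',c')\,dt$$
show that $DE_x$ is $C^{k-1}$-uniform.

A transition map $\Theta$ is an isometry for $g_0$, so $\Theta=\exp\circ D\Theta(0)\circ\exp^{-1}$ is $C^{k-1}$-uniform. The transformation law for Christoffel symbols expresses $D^2\Theta$ through $\Theta$, $D\Theta$ and the symbols. This gives one more derivative. ∎

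**Proposition 4.2.** *For every $\tau_0>0$, the functions $\lambda\mapsto d_\lambda(x,y)/d_0(x,y)$ with $d_0(x,y)\ge\tau_0$ are $C^k$-uniform.*

*Proof.* Fix $\tau\le\tau_0$ small compared with the radii in Lemma 4.1. Cut the unit speed $g_0$-geodesic $c$ from $x$ to $y$ at points $x=x_0,\dots,x_N=y$, into pieces whose lengths lie in $[\tau/2,\tau]$.

For $0<i<N$, take in the chart $\phi_{x_i}$ the linear hyperplane that is $g_0$-orthogonal to $c$ at $x_i$. Parametrize it by a Euclidean isometry, and let $\sigma_i(u_i)\in X$ be the resulting hypersurface. Let $\sigma_0\equiv x$ and $\sigma_N\equiv y$. Put
$$s_i=d_\lambda(\sigma_i(u_i),\sigma_{i+1}(u_{i+1})),\qquad S(\lambda,u)=\sum_{i=0}^{N-1}s_i .$$
At the origin $s_i\ge\tau/2$, so the $s_i$ are $C^k$-uniform by Lemma 4.1.

Give the space of sequences $u=(u_i)$ the norm $\max_i|u_i|$. Each component of $\Phi=(\partial_{u_i}S)_i$ involves only two of the $s_i$. Hence the maps $\Phi$ are $C^{k-1}$-uniform, independently of $N$. Also $\Phi(0,0)=0$.

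Let $Q=\partial_u\Phi(0,0)$. Given $\xi=(\xi_i)$, let $J$ be the broken normal Jacobi field along $c$ that equals $D\sigma_i(0)\xi_i$ at $x_i$ and vanishes at both ends. In the second variation formula the boundary terms cancel, so
$$\langle Q\xi,\xi\rangle=\int\big(|J'|^2-\langle R(J,c')c',J\rangle\big)\ge\int\big(|J'|^2+|J|^2\big)\ge c_1\sum_i|\xi_i|^2,$$
where $R$ is the curvature tensor. The last step is the Sobolev inequality on each piece. Thus $Q$ is symmetric and block tridiagonal, with $c_1\le Q\le c_2$ on $\ell^2$ for uniform constants $0<c_1<c_2$.

As in [DMS], write $Q^{-1}=c_2^{-1}\sum_{n\ge0}(I-Q/c_2)^n$. The $(i,j)$ block of the $n$-th term vanishes for $n<|i-j|$. Therefore
$$\|(Q^{-1})_{ij}\|\le c_1^{-1}(1-c_1/c_2)^{|i-j|},$$
and $Q^{-1}$ is uniformly bounded for the max norm. The implicit function theorem gives $C^{k-1}$-uniform solutions $u(\lambda)$ of $\Phi=0$, with $u(0)=0$.

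Consider the broken $g_\lambda$-geodesic through the points $\sigma_i(u_i(\lambda))$. The equation $\Phi=0$ says that, at each break, the incoming and outgoing unit vectors have the same component tangent to the hypersurface. At $\lambda=0$ both vectors equal the unit normal. By equicontinuity, both normal components remain positive on a uniform ball of parameters, so the two vectors coincide there. The path is then a geodesic, and
$$d_\lambda(x,y)=S(\lambda,u(\lambda)).$$

Since $\Phi=0$, differentiation gives
$$\partial_\lambda d_\lambda(x,y)=\sum_i(\partial_\lambda s_i)(\lambda,u_i(\lambda),u_{i+1}(\lambda)).$$
This is a sum of $N\le2d_0(x,y)/\tau$ functions from a $C^{k-1}$-uniform collection. ∎

## 5. Proof of Theorem A

**Finite $k$ and $k=\omega$.** We check the hypotheses of Proposition 3.1 for $\ell_\lambda(\gamma)=d_\lambda(o,\gamma o)$, on a small cube $U$. Proposition 4.2, with $\tau_0=\min(1,\min_{\gamma\ne\mathrm{id}}|\gamma|)$, gives (H3).

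The metrics $d_\lambda$ are CAT($-1$) and uniformly bi-Lipschitz to $d_0$. Up to a bounded error, a Gromov product is the distance from the base point to the geodesic. So the Morse lemma [BH, III.H.1.7] gives $(y|z)^{\lambda}\ge\kappa(y|z)-C$ for some $\kappa>0$, where the superscript refers to $d_\lambda$.

Put $\beta_{x,y}(\lambda)=d_\lambda(x,y)-d_\lambda(o,y)$. Applying (2) to $d_\lambda$ gives
$$\sup_U|\beta_{x,y}-\beta_{x,z}|\le C_1e^{C_1d_0(o,x)-\kappa(y|z)}.\tag{10}$$
Since $b_{a,\eta}=\beta_{a^{-1}o,\,\eta o}$, this proves (H1).

For (H2), let $x=a^{-1}o$ and $n_0=\lceil(1+C_1/\kappa)|a|\rceil+1$. If $|\eta|\le n_0$, then (H2) follows directly from Proposition 4.2. Otherwise, for $n\ge n_0$, let $z_n$ be the point of $[o,\eta o]$ at distance $\min(n,|\eta|)$ from $o$, and put $f_n=\beta_{x,z_n}$. Proposition 4.2 and (10) give
$$\|f_n\|_{(0)}\le Cn,\qquad\sup_U|f_{n+1}-f_n|\le Ce^{-\kappa(n-n_0)}.$$
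For large $n$ we have $f_n=b_{a,\eta}$. By (9),
$$\|b_{a,\eta}\|_{(1)}\le Cn_0+C\sum_{n\ge n_0}ne^{-\theta_0\kappa(n-n_0)}\le C'(1+|a|).$$
So Proposition 3.1 applies, and $h(g_\lambda)=\Delta(\ell_\lambda)$ is $C^k$ near $0$.

**The case $k=\infty$.** It suffices to show that $g_\lambda$ is SPR for all small $\lambda$. We can then apply the finite case at each such parameter, for every order. This openness is due to [ST]; we include the argument.

Let $D$ bound the Hausdorff distance between $g_0$- and $g_\lambda$-geodesics with the same endpoints. Take a compact set $K'$ with $\Gamma K'\supset\overline B(o,r_0+D+1)$, and fix $x\in K$. Let $\gamma$ belong to the set $\Gamma^\lambda_{K'}$ defined using $g_\lambda$, with witnesses $x',y'\in K'$.

Outside a bounded distance from its endpoints, the $g_0$-geodesic $[x,\gamma x]$ stays within $1$ of the $g_0$-geodesic from $x'$ to $\gamma y'$. There it is within $D+1$ of the corresponding $g_\lambda$-geodesic. So it meets $\Gamma K$ only within a bounded distance of its endpoints.

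By Lemma 2.3(a), the $g_0$-exponent of $\Gamma^\lambda_{K'}$ is at most $\delta(\Gamma_K)$. Passing from $g_0$ to $g_\lambda$ changes all exponents by a factor at most $e^{C|\lambda|}$. Hence the gap persists for small $\lambda$.

**Formula (1).** We may take $k=3$. Let $Z(\psi)=\sum e^{-\psi(\gamma)}$. Differentiating (7) shows that, for each $\varphi\in\mathcal H_{\mathbb R}$, the limit $\langle\varphi\rangle$ exists and equals $D\mu(\psi^0)\varphi/D\mu(\psi^0)\ell_0$. This applies to $\dot\ell$ and $\ddot\ell$.

The curve $\psi^\lambda=h(g_\lambda)\ell_\lambda$ is $C^2$ in $\mathcal H_{\mathbb R}$ and satisfies $\mu(\psi^\lambda)=1$. Hence
$$1-\mu(\psi^\lambda+t\ell_0)=-t\int_0^1D\mu(\psi^\lambda+st\ell_0)\ell_0\,ds .$$
By (7) and (8), for small $t>0$ we have $Z(\psi^\lambda+t\ell_0)=Y(t,\lambda)/t$, where $Y$ is $C^2$ near $(0,0)$ and $Y(0,0)>0$.

Set $\lambda=0$ and let $t\downarrow0$. Then $-\partial_tZ\sim Y(0,0)/t^2$, while $\partial_\lambda Z$ and $\partial^2_\lambda Z$ are $O(1/t)$. For $t>0$ the series can be differentiated term by term, because the derivatives of $\psi^\lambda(\gamma)$ are $O(1+|\gamma|)$. We obtain
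$$\langle\dot\psi\rangle=0,\qquad\langle\dot\psi^2-\ddot\psi\rangle=0 .$$
Substituting $\dot\psi=\dot h\ell_0+h\dot\ell$ and $\ddot\psi=\ddot h\ell_0+2\dot h\dot\ell+h\ddot\ell$ gives (1). ∎

## 6. Proof of Theorem B

Let $\pi:X\to M$ be the covering map, and let $h=h(g_0)$. By hypothesis, $\delta(\Gamma_K)=h$ for every $K$. So we can choose inductively compact sets $K_j\subset B(o,r_j)$, with $r_j\ge1$, and numbers $T_j\ge jr_j$ such that
$$\#\{\gamma\in\Gamma_{K_j}:|\gamma|\le T_j\}\ge e^{(h-1/j)T_j},\qquad\pi(K_{j+1})\supset\overline B(\pi o,T_j+4r_j+3).$$
The sets $V_j=\overline B(\pi o,T_j+4r_j)\setminus\pi(K_j)$ are at mutual distance at least $3$.

Let $f_0=(-1)^j$ on the $1$-neighbourhood of $V_j$, and $f_0=0$ elsewhere. Lift $f_0$ to $X$ and put
$$f(x)=\frac{\int_X\vartheta(d_0(x,y)^2)f_0(y)\,dy}{\int_X\vartheta(d_0(x,y)^2)\,dy}.$$
Here $\vartheta\ge0$ is smooth, $\vartheta(0)>0$, and $\vartheta$ is supported in a sufficiently small neighbourhood of $0$.

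The function $f$ descends to $M$, takes values in $[-1,1]$, and equals $(-1)^j$ on $V_j$. By Lemma 4.1, the functions $f\circ\phi_x$ are $C^k$-uniform. Hence, for small $t$, the metrics $g_t=e^{2tf}g_0$ have a common negative curvature bound and form a uniformly $C^k$ family.

Since $g_t\ge e^{-2|t|}g_0$, we have $h(g_t)\le e^{|t|}h$.

For the reverse inequality, consider only those $j$ with $(-1)^jt=-|t|$. Let $\gamma\in\Gamma_{K_j}$ with $|\gamma|\le T_j$, and let $x,y\in K_j$ be witnesses. The path
$$[o,x]\cup[x,\gamma y]\cup[\gamma y,\gamma o]$$
has $g_0$-length at most $T_j+4r_j$. It projects into $V_j$, except for a part of length at most $6r_j$. Therefore
$$d_{g_t}(o,\gamma o)\le e^{-|t|}(T_j+4r_j)+6e^{|t|}r_j=(e^{-|t|}+o(1))T_j$$
as $j\to\infty$. There are at least $e^{(h-1/j)T_j}$ such elements $\gamma$, so $h(g_t)\ge e^{|t|}h$. ∎

## 7. Proof of Theorem C

Choose $o\in\mathbb H^3$ with trivial stabilizer in $\Gamma$, and conjugate so that $o$ is the point fixed by $\mathrm{SU}(2)$. Put $\gamma_z=f_z\gamma f_z^{-1}$ and $\ell_z(\gamma)=d(o,\gamma_zo)$. The map $\gamma_z$ depends holomorphically on $z$, since it sends $f_z(p)$ to $f_z(\gamma p)$ for any three given points $p$. Lift it to a holomorphic matrix $A_\gamma(z)\in\mathrm{SL}_2(\mathbb C)$. For the Hilbert–Schmidt norm,
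$$\|A_\gamma(z)\|^2=2\cosh\ell_z(\gamma).$$
We verify (H1) and (H2) with $k=\omega$ and $\lambda=(\operatorname{Re}z,\operatorname{Im}z)$.

**(H1).** By the $\lambda$-lemma [MSS], the $f_z$ are uniformly quasiconformal for $z$ near $0$, and $f_z\to\mathrm{id}$ uniformly as $z\to0$. They extend to uniformly bi-Lipschitz homeomorphisms $\Psi_z$ of $\mathbb H^3$ [TV].

The Morse lemma, applied to two geodesics through $o$, bounds $d(o,\Psi_zo)$. It also bounds the distance between $\Psi_z$ and $\gamma_z^{-1}\Psi_z\gamma$, which have the same boundary values. Thus $d(\Psi_z(\gamma o),\gamma_zo)\le C$. It follows that
$$C^{-1}|\gamma|-C\le\ell_z(\gamma)\le C|\gamma|+C,\qquad(\eta_zo|\eta'_zo)\ge\kappa(\eta|\eta')-C.\tag{11}$$
Now (H1) follows from (2), as in (10).

**(H2).** We claim that $[A_\gamma(z)]\to[A_\gamma(0)]$ in projective space as $z\to0$, uniformly in $\gamma$. If not, there are $z_n\to0$ and distinct $\gamma_n$ with
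$$[A_{\gamma_n}(0)]\to[B],\qquad[A_{\gamma_n}(z_n)]\to[B']\ne[B].$$
By discreteness, $B$ has rank one. So $\gamma_n\to\operatorname{im}B$ locally uniformly off $\ker B$, and $\gamma_n^{-1}\to\ker B$ locally uniformly off $\operatorname{im}B$. Since $f_{z_n}\to\mathrm{id}$, the same holds for $(\gamma_n)_{z_n}$. Hence $B'$ has the same kernel and image as $B$, a contradiction.

Define $u_\gamma$ by $e^{u_\gamma(z)}=\langle A_\gamma(z),A_\gamma(0)\rangle/\|A_\gamma(0)\|$ with $u_\gamma(0)$ real, and write $A_\gamma=e^{u_\gamma}B_\gamma$. By the claim, on a polydisc independent of $\gamma$, both factors are holomorphic, with
$$\|B_\gamma(0)\|=1,\qquad\|B_\gamma(z)-B_\gamma(0)\|\le\tfrac1{10}.$$
Thus $2\operatorname{Re}u_\gamma(z)=\ell_z(\gamma)+O(1)$. The triangle inequality and (11) give $|\operatorname{Re}(u_{a\eta}-u_\eta)|\le C(1+|a|)$. This difference is real at $0$, so the Borel–Carathéodory inequality gives
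$$|u_{a\eta}-u_\eta|\le C(1+|a|)\tag{12}$$
on a smaller polydisc.

Complexify the parameter as $(z,w)$, with real locus $w=\bar z$. Then $\|A_\gamma\|^2$ extends holomorphically as
$$N_\gamma(z,w)=e^{u_\gamma(z)+\overline{u_\gamma(\bar w)}}\,\langle B_\gamma(z),B_\gamma(\bar w)\rangle ,$$
and the last factor is within $1/4$ of $1$. By (11), we have $|N_\gamma|\ge4$ on the polydisc for all but finitely many $\gamma$. For these elements, $\ell_z(\gamma)$ has the holomorphic extension
$$\log N_\gamma+\log\frac{1+\sqrt{1-4N_\gamma^{-2}}}2=u_\gamma(z)+\overline{u_\gamma(\bar w)}+O(1).$$

For each of the finitely many other elements, $\ell_z(\gamma)$ is real analytic near $0$, because either $\gamma=\mathrm{id}$ or $\ell_0(\gamma)>0$. After shrinking the polydisc, the same description therefore holds for all $\gamma$. Together with (12), this proves (H2), and Proposition 3.1 completes the proof. ∎
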